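\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\HH}{\mathbf{HH}_{*}}
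\newcommand{\HHc}{\mathbf{HH}^{*}}
\newcommand{\Lin}{\mathrm{LinCat}_{\bA}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Prk}{\mathrm{Pr}}
\newcommand{\Spt}{\mathrm{Sp}}
\newcommand{\Ass}{\mathrm{Ass}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\co}{\mathrm{co}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\PSh}{PSh}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\BR}{BR}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Relative Calabi-Yau structures and the cyclic Deligne conjecture in all genera}
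\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Brav and Rozenblyum, a relative Calabi-Yau structure on a linear functor makes its relative Hochschild cochains a framed $E_2$-algebra, that is, an algebra over surfaces of genus zero. We extend this action to surfaces of every genus, obtaining a two-dimensional topological field theory with positive boundary. The result holds for smooth and for proper categories, in any Calabi-Yau dimension, and over any stable base, including the sphere spectrum. The main step is to show that relative Calabi-Yau structures on a functor are the same as absolute Calabi-Yau structures on its ``interior'', formed by attaching sheaves on a half-line along the boundary. As an application, we obtain chain-level string topology operations of all genera on the relative loop homology $H_*(LM,L\partial M)$ of a compact oriented manifold with boundary.
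\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cup product and the Gerstenhaber bracket on Hochschild cohomology come from an action of the little $2$-disks operad on Hochschild cochains; this is the Deligne conjecture. A Calabi-Yau structure identifies the cochains with a shift of the Hochschild chains, or of their dual. The cyclic Deligne conjecture asks that the resulting circle action extend the $E_2$-structure to a framed one. Framed little disks are surfaces of genus zero with one output, and the work of Costello \cite{Cos1} and Lurie \cite{Lur} explains this structure, for a single Calabi-Yau category, as the genus zero part of a topological field theory.

Brav and Rozenblyum \cite{BR} proved the cyclic Deligne conjecture over an arbitrary base, and extended it to the relative Calabi-Yau structures of Brav-Dyckerhoff \cite{BD}. Such a structure on a functor $f:\bC\to\bD$ is an analogue of an orientation of a manifold $\bD$ with boundary $\bC$. In the smooth case their framed $E_2$-algebra lives on
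\[
\HHc(\bC\to\bD)\simeq\HH(\bC\to\bD)[-d],\qquad \HH(\bC\to\bD):=\cof\big(\HH(\bC)\to\HH(\bD)\big).
\]
They point out that this includes examples outside the reach of the usual constructions of field theories. Indeed $\bD$ is in general not Calabi-Yau, and the cofiber is not given as the Hochschild homology of a category.

We show that the field theory exists nonetheless. A \emph{field theory of degree $d$} on an object $H$ assigns to an oriented surface $W$ with $p$ inputs and $q$ outputs a map
\[
\lambda_d(W)\otimes H^{\otimes p}\to H^{\otimes q},
\]
where $\lambda_d(W)$ is a sphere of dimension $d\chi(W)$. These maps are parametrized by the moduli spaces $B\Diff_\partial(W)$, and are coherently compatible with gluing and disjoint union. The precise definition is in \ref{twist}. Throughout, relative Calabi-Yau structures are assumed to be non-degenerate on the boundary, as they are when \cite{BR} derives orientations from them.

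\begin{thm}[Relative cyclic Deligne conjecture in all genera]\label{intro-main}
Let $\bA$ be a stable presentably symmetric monoidal category. Let $f:\bC\to\bD$ be a dualizable functor between smooth $\bA$-linear categories, with a relative left Calabi-Yau structure of dimension $d$. Then $\HH(\bC\to\bD)$ carries a field theory of degree $d$, defined on all surfaces each of whose components has an output, with the following properties.
\begin{enumerate}
\item Surfaces of genus zero with one output act by the framed $E_2$-structure of \cite{BR}.
\item The cylinder with two outputs gives, up to sign, the image in $\HH(\bC\to\bD)^{\otimes2}$ of the Chern character of the diagonal of $\bD$.
\item The boundary map $\HH(\bC\to\bD)\to\HH(\bC)[1]=\HH(\bC\to0)$ is a map of field theories.
\end{enumerate}
Dually, a relative right Calabi-Yau structure on a dualizable functor $\bD\to\bC$ between proper categories gives a field theory on $\fib(\HH(\bD)\to\HH(\bC))$, defined on all surfaces each of whose components has an input, with the dual properties.
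\end{thm}

The new operations can be non-zero when $\bC\neq0$; see \ref{cubic}. For local systems, the theorem specializes as follows.

\begin{thm}\label{intro-string}
Let $E$ be a commutative ring spectrum and $M$ a compact $E$-oriented $d$-manifold with boundary. The genus zero string topology operations of \cite{BR} on $\mathbf H_*(LM,L\partial M;E)$ extend to a field theory of degree $d$ in $E$-modules, defined on all surfaces each of whose components has an output.
\end{thm}

The idea of the proof is that an oriented manifold with boundary becomes an oriented manifold without boundary once an infinite collar is attached. Dualizable categories are flexible enough to allow the same operation. In Section \ref{sec-interior} we prove the following.

\begin{thm}\label{intro-interior}
Let $f:\bD\to\bC$ be a dualizable functor between proper $\bA$-linear categories, and define its \emph{interior}
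\[
\bY:=\bD\times_{\bC}\Sh([0,\infty);\bC)
\]
using the stalk at $0$. Then $\bY$ is dualizable and proper, and $\HH(\bY)\simeq\fib(\HH(\bD)\to\HH(\bC))$. Under this identification, absolute right Calabi-Yau structures of dimension $d$ on $\bY$ are exactly relative right Calabi-Yau structures of dimension $d$ on $f$.
\end{thm}

We prove this in a general $2$-categorical setting. There the smooth case follows by reversing $2$-morphisms, although the interior is then a formal object and no longer a linear category. Section \ref{sec-tft} attaches a field theory to an absolute Calabi-Yau object. In Section \ref{sec-main} we combine the two results, and identify the genus zero part with the structure of \cite{BR}, using naturality and the rigidity of the framed little disks operad.

\sssec{Related work}
The closest earlier result is \cite{BR}. All genus operations in the absolute case were constructed by Costello \cite{Cos1} and Kontsevich-Soibelman \cite{KS} for proper categories in characteristic zero, and by Wahl-Westerland \cite{WW} for Frobenius algebras over the integers. Barkan-Steinebrunner-Zhang \cite{BSZ} extend open field theories to open-closed ones in a general symmetric monoidal $\infty$-category, and we use their theorem. Kontsevich-Takeda-Vlassopoulos \cite{KTV} treat pre-Calabi-Yau categories over a field of characteristic zero. Their operations act on absolute Hochschild chains, and in general require both an input and an output. For higher genus string topology, see Godin \cite{God} and Bianchi \cite{Bia}. We do not compare our operations with those of \cite{KTV,God,Bia}.

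That a Calabi-Yau object determines a field theory is Lurie's non-compact cobordism hypothesis \cite[\S4.2]{Lur}, and we claim no novelty for it. His proof is a sketch, and the treatment in \cite{BSZ} takes one step from forthcoming work. We therefore include in Section \ref{sec-tft} a proof of the form that we need, following Lurie's outline. The interior is modelled on the mapping cone of a homomorphism of $C^*$-algebras, and on Efimov's use of sheaves on the line in the $K$-theory of dualizable categories \cite{Efi}.

\ssec{Notation and Conventions}

\sssec{}
Categories are $\infty$-categories, and $2$-categories are $(\infty,2)$-categories. In a $2$-category $\cB$, the right adjoint of $u$ is written $u^r$. Reversing $1$-morphisms gives $\cB^{\op}$, and reversing $2$-morphisms gives $\cB^{\co}$. If $\cB$ is symmetric monoidal, we put $\Omega\cB=\cB(1,1)$. We call $\cB$ \emph{locally stable} if its mapping categories are stable, and composition and tensor product are exact in each variable.

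We fix a stable presentably symmetric monoidal category $\bA$, and write $\Lin$ for the $2$-category of presentable $\bA$-module categories. A \emph{dualizable functor} is a left adjoint in $\Lin$ between dualizable objects. Manifolds are oriented unless we say otherwise.

\sssec{}\label{2rings}
For an uncountable regular cardinal $\kappa$, let $\Prk$ be the presentably symmetric monoidal category of $\kappa$-compactly generated categories, with the continuous functors that preserve $\kappa$-compact objects. Finite limits in $\Prk$ are computed on underlying categories. We take $\kappa$ so large that the finitely many categories, functors, adjoints and duality data given at the outset lie in $\Prk$, and that their Hochschild chains and cochains are $\kappa$-compact. We may then take $\Lin=\Mod_{\bA}(\Prk)$.

A \emph{$2$-ring} is a commutative $\Prk$-algebra $\fB$ in presentable categories such that $\fB(1,-):\fB\to\Prk$ preserves colimits and tensors. Its enrichment in $\Prk$ makes it a symmetric monoidal $2$-category. It has limits and internal Homs $[-,-]$, and is tensored over $\Omega\fB$-module categories. We call it \emph{stable} if it is locally stable, as $\Lin$ is.

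A small locally stable symmetric monoidal $2$-category $\cB$ freely generates a stable $2$-ring $\widehat{\cB}$: apply $\mathrm{Ind}$ to the mapping categories, and take enriched presheaves with Day convolution \cite{Hin}. The symmetric monoidal $2$-functor $\cB\to\widehat{\cB}$ is exact and fully faithful on mapping categories.

\section{Relative Calabi-Yau structures as absolute ones}\label{sec-interior}

\ssec{Traces and Calabi-Yau structures}

\sssec{}\label{traces}
Let $\cB$ be a symmetric monoidal $2$-category. An endomorphism $\varphi$ of a dualizable object $Z$ has a trace $\tr\varphi\in\Omega\cB$, and $\HH(Z):=\tr\id_Z$. We use the following facts from \cite[\S\S2--3]{HSS}.
\begin{enumerate}
\item The trace is a symmetric monoidal functor of the pair $(Z,\varphi)$, natural in $\cB$. Here a morphism $(Z,\varphi)\to(Z',\varphi')$ is a left adjoint $u:Z\to Z'$ with a map $u\varphi\to\varphi'u$. In particular there are maps
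\begin{equation}\label{trmap}
\Map(u\varphi,u)\to\Map(\tr\varphi,\HH(Z')),
\end{equation}
functorial in $\varphi$ and under postcomposition of $u$ with left adjoints.
\item The functor $\HH$ takes values in objects with circle action. The equivariant map $\HH(u)$ is the Hochschild homology of $u$, regarded as a dualizable object in the $2$-category $\cB^{\to}$ of arrows and oplax squares.
\item Let $\cB$ be locally stable, and let $Z'\xrightarrow{j}Z\xrightarrow{p}Z''$ be left adjoints between dualizable objects. Suppose that $j$ and $p^r$ are fully faithful, $pj=0$, and $jj^r\to\id\to p^rp$ is exact. Then $\HH(Z')\to\HH(Z)\to\HH(Z'')$ is exact.
\end{enumerate}
These constructions are symmetric under passage to mates. Thus $u^r$, which is a left adjoint in $\cB^{\co}$, induces the opposite of $\HH(u)$. Likewise $(u^r)^\vee$ induces $\HH(u)$ under the identifications $\HH(Z^\vee)\simeq\HH(Z)$.

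\sssec{}
Let $\cB$ be locally stable. A dualizable object $Z$ is \emph{proper} if $\ev_Z$ has a right adjoint. The corresponding endomorphism is the Serre functor $\mathsf S_Z$. A \emph{Calabi-Yau structure} of dimension $d$ on a proper object is a circle-invariant map $\theta:\HH(Z)\to1[-d]$ whose adjoint $\theta^\sharp:\id_Z\to\mathsf S_Z[-d]$ is invertible. In other words, $\theta$ is the counit of an adjunction $\ev\dashv\coev[-d]$. By the Yoneda lemma, it is equivalent to ask that
\[
\theta_\varphi:\Map(\varphi,\id_Z)\to\Map(\tr\varphi,\HH(Z))\xrightarrow{\theta}\Map(\tr\varphi,1[-d])
\]
be invertible for every $\varphi\in\End(Z)$.

\sssec{}\label{relcy}
Let $f:\bD\to\bC$ be a left adjoint between proper objects, and put
\[
H(f):=\fib\big(\HH(\bD)\to\HH(\bC)\big).
\]
A \emph{relative Calabi-Yau structure} of dimension $d$ is a circle-invariant map $\theta:H(f)\to1[-d]$ satisfying two conditions.
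\begin{enumerate}
\item[(R1)] The composite $\overline\theta:\HH(\bC)\to H(f)[1]\to1[1-d]$ is a Calabi-Yau structure on $\bC$.
\item[(R2)] For every $e\in\End(\bD)$, the following composite, induced by \eqref{trmap} and $\theta$, is invertible:
\[
\fib\big(\Map(e,\id_{\bD})\to\Map(fe,f)\big)\to\Map(\tr e,H(f))\to\Map(\tr e,1[-d]).
\]
\end{enumerate}
By the Yoneda lemma, (R2) says that the induced map $\fib(\id_{\bD}\to f^rf)\to\mathsf S_{\bD}[-d]$ is invertible. So for $\cB=\Lin$ we recover the relative right Calabi-Yau structures of \cite[\S4.3]{BR} that are non-degenerate on the boundary.

Smooth objects of $\Lin$ are proper objects of $\Lin^{\co}$. A dualizable functor $f:\bC\to\bD$ gives the left adjoint $f^r:\bD\to\bC$ in $\Lin^{\co}$, and $H(f^r)$ is $\HH(\bC\to\bD)$ viewed in $\bA^{\op}$. Condition (R2) now says that $\mathrm{Id}^!_{\bD}[d]\to\cof(ff^r\to\id_{\bD})$ is invertible, where $\mathrm{Id}^!_{\bD}$ is the inverse dualizing functor. So we also recover the relative left Calabi-Yau structures of \cite[\S4.1]{BR}. In general, a \emph{smooth} Calabi-Yau structure in $\cB$ means a Calabi-Yau structure in $\cB^{\co}$.

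\ssec{Excision squares}

\sssec{}
Consider a commutative square of left adjoints in a locally stable $2$-category, with diagonal $h=fp\simeq iq$:
\begin{equation}\label{square}
\vcenter{\xymatrix{\bY\ar[r]^q\ar[d]_p&\mathbf P\ar[d]^i\\ \bD\ar[r]^f&\bC.}}
\end{equation}
We call it an \emph{excision square} if the following hold.
\begin{enumerate}
\item[(E1)] The counits $pp^r\to\id$ and $ii^r\to\id$ are invertible.
\item[(E2)] The mates $qp^r\to i^rf$ and $pq^r\to f^ri$ are invertible.
\item[(E3)] The units give an isomorphism $\id_{\bY}\simeq p^rp\times_{h^rh}q^rq$.
\item[(E4)] The cone of the counit $qq^r\to\id$ has the form $i^rci$, with $c\in\End(\bC)$.
\end{enumerate}
These conditions are preserved by every locally exact $2$-functor. They are also self-dual: the right adjoints of an excision square in $\cB$ form an excision square in $\cB^{\op}$.

\begin{lem}\label{cartesian}
An excision square is cartesian.
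\end{lem}

\begin{proof}
For any object $T$, the functor $\cB(T,\bY)\to\cB(T,\bD)\times_{\cB(T,\bC)}\cB(T,\mathbf P)$ has the right adjoint
\[
(x,y)\mapsto p^rx\times_{h^riy}q^ry.
\]
The unit is invertible by (E3). By (E1) and (E2), the first component of the counit is the isomorphism $x\times_{f^riy}f^riy\to x$. By (E2) and (E4), the cone of the second component lies in the image of $i^r$. This cone is killed by $i$, because the first component is invertible. Hence it is zero by (E1).
\end{proof}

\begin{lem}\label{pullback}
In a stable $2$-ring, let $f$ and $i$ be left adjoints with $i^r$ fully faithful, and let \eqref{square} be their pullback. Then \eqref{square} is an excision square. If $\bC,\bD,\mathbf P$ are dualizable, or proper, then so is $\bY$.
\end{lem}

\begin{proof}
The formula for mapping spaces in a pullback shows that $p$ and $q$ have the right adjoints
\[
p^rx=(x,\ i^rfx),\qquad q^ry=\big(f^riy,\ y\times_{i^riy}i^rff^riy\big),
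\]
and that (E3) holds. These formulas give (E1), (E2) and (E4), with $c=\cof(ff^r\to\id)$.

For any $T$, the $2$-functors $[-,1]\otimes T$ and $[-,T]$ are locally exact. By self-duality and Lemma \ref{cartesian}, both carry the square of right adjoints to a cartesian square. If the natural map between them is invertible at $\bC,\bD,\mathbf P$, it is therefore invertible at $\bY$. This proves dualizability.

By (E3), $\ev_{\bY}$ is the pullback of the three morphisms
\begin{equation}\label{evs}
\ev_{\bY}\circ(\id\otimes u^ru)\simeq\ev\circ\big((u^r)^\vee\otimes u\big),\qquad u=p,h,q.
\end{equation}
If $\bC,\bD,\mathbf P$ are proper, these are left adjoints. It remains to see that left adjoints are closed under finite limits. Postcomposition with any $v$ has a right adjoint on mapping categories, and $v$ is a left adjoint exactly when these right adjoints commute with precomposition. Since they depend exactly on $v$, the condition is closed under finite limits.
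\end{proof}

\ssec{The interior of a functor}

\sssec{}\label{halfline}
Let $\bK$ and $\bK^\circ$ be the categories of sheaves of spectra on $[0,\infty)$ and $(0,\infty)$. Extension by zero and the stalk at $0$ give a sequence
\begin{equation}\label{Kseq}
\bK^\circ\xrightarrow{j}\bK\xrightarrow{i}\Spt
\end{equation}
as in \ref{traces}(3).

Recall that for locally compact Hausdorff spaces one has $\Sh(X)\otimes\Sh(X')\simeq\Sh(X\times X')$, and that $\Sh(X)$ is self-dual, with evaluation $\Gamma_c\Delta^*$ and coevaluation $\Delta_*\mathbb S$ (see \cite{Vol,KSZ}). Hence $\HH(\Sh(X))=\Gamma_c(X;\mathbb S)$, and in particular
\[
\HH(\bK)=0.
\]
For our two spaces, the right adjoint of $\Gamma_c$ sends a spectrum $E$ to the constant sheaf $E[1]$ on $(0,\infty)$, extended by zero; this can be checked on intervals. That functor is continuous, as is $\Delta_*$. So $\bK$ and $\bK^\circ$ are proper, and $\mathsf S_{\bK^\circ}\simeq\id[1]$.

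The sequence \eqref{Kseq} gives an equivariant isomorphism $\sigma:\HH(\bK^\circ)\simeq\mathbb S[-1]$. Its adjoint $\sigma^\sharp$ is therefore a generator of the group
\[
\pi_0\Map(\id_{\bK^\circ},\id_{\bK^\circ})=\pi_0\Gamma((0,\infty);\mathbb S)=\mathbb Z.
\]
Thus $\sigma^\sharp=\pm1$, and $\sigma$ is a Calabi-Yau structure of dimension $1$.

\sssec{}
Let $f:\bD\to\bC$ be a left adjoint between proper objects of a stable $2$-ring. Its \emph{interior} is
\[
\bY:=\bD\times_{\bC}(\bK\otimes\bC).
\]
We keep the notation of \eqref{square}, with $\mathbf P=\bK\otimes\bC$, and put $\bY^\circ=\bK^\circ\otimes\bC$. The morphism $k=(0,j):\bY^\circ\to\bY$ is fully faithful, and it satisfies $k^r=j^rq$ and $k=q^rj$. Applying $p$ and $q$ shows that
\begin{equation}\label{triangle}
kk^r\to\id_{\bY}\to p^rp
\end{equation}
is exact. For example, the interior of $0\to\bC$ is $\bY^\circ$, and the interior of the diagonal $\Spt\to\Spt\times\Spt$ is $\Sh(\mathbb R)$.

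The following result contains Theorem \ref{intro-interior}.

\begin{thm}\label{interior}
The object $\bY$ is dualizable and proper, and there is a circle-equivariant isomorphism $\HH(\bY)\simeq H(f)$. A circle-invariant map $\theta:H(f)\to1[-d]$ is a relative Calabi-Yau structure on $f$ if and only if it is a Calabi-Yau structure on $\bY$.
\end{thm}

\sssec{Proof of Theorem \ref{interior}, Step 1}
Lemma \ref{pullback} gives dualizability and properness. Apply \ref{traces}(3) to $\bY^\circ\to\bY\to\bD$ and to $\bY^\circ\to\mathbf P\to\bC$. It follows that $\HH$ carries \eqref{square} to a cartesian square. As $\HH(\mathbf P)=\HH(\bK)\otimes\HH(\bC)=0$, we obtain $\HH(\bY)\simeq H(f)$.

Under this isomorphism, the restriction $\theta^\circ$ of $\theta$ along $k$ is $\pm\sigma\otimes\overline\theta$. Now $\sigma^\sharp$ is invertible, and the functor $\id_{\bK^\circ}\otimes-$ is conservative, as one sees by taking a stalk. Therefore $\theta^\circ$ is a Calabi-Yau structure on $\bY^\circ$ if and only if (R1) holds.

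\sssec{Step 2}
We compute maps to the identity of $\bY$. By the self-duality of $\bK$, the category $\End(\mathbf P)$ consists of the $\End(\bC)$-valued sheaves on the quadrant $[0,\infty)^2$. The functor $\psi\mapsto j^r\psi j$ is restriction to the open quadrant, and the identity is the constant sheaf on the diagonal with value $\id_{\bC}$.

A constant sheaf has the same sections on all nonempty intervals. So a constant sheaf on $[0,\infty)$ is the direct image of its restriction to $(0,\infty)$. Hence $\id_{\mathbf P}$ is the direct image of its restriction to the open quadrant, and
\[
\Map(\psi,\id_{\mathbf P})\simeq\Map(j^r\psi j,\id_{\bY^\circ}).
\]
For $\varphi\in\End(\bY)$, put $e=p\varphi p^r$ and $a=k^r\varphi k$. The definition of $\bY$, the adjunctions and the last formula give
\begin{equation}\label{mapstoid}
\begin{aligned}
\Map(\varphi,\id_{\bY})&\simeq\Map(p\varphi,p)\times_{\Map(h\varphi,h)}\Map(q\varphi,q)\\
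&\simeq\Map(e,\id_{\bD})\times_{\Map(fe,f)}\Map(a,\id_{\bY^\circ}).
\end{aligned}
\end{equation}

\sssec{Step 3: Conclusion}
The endomorphisms $\varphi$ such that $\theta_{\varphi[n]}$ is invertible for all $n$ form the left orthogonal of the cone of $\theta^\sharp$. They are therefore closed under extensions. Composing $\varphi$ with \eqref{triangle} on both sides, we see that it suffices to test $\theta_\varphi$ on the following three classes.

\emph{Case 1: $\varphi=kbp$ or $\varphi=p^rbk^r$.} Here $e=0$ and $a=0$, so the source of $\theta_\varphi$ is contractible by \eqref{mapstoid}. Since $pk=0$ and $k^rp^r=0$, cyclicity gives $\tr\varphi=0$. So $\theta_\varphi$ is invertible.

\emph{Case 2: $\varphi=kak^r$.} The morphism $k:(\bY^\circ,a)\to(\bY,\varphi)$ induces an isomorphism of traces. Together with \eqref{mapstoid}, it identifies $\theta_\varphi$ with $\theta^\circ_a$. By Step 1, these maps are all invertible if and only if (R1) holds.

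\emph{Case 3: $\varphi=p^rep$.} The morphism $p:(\bY,\varphi)\to(\bD,e)$ induces an isomorphism of traces. The maps \eqref{trmap} for $u=\id,p,q,h$ form a map of squares. Its source is cartesian by \eqref{mapstoid}, and its target is cartesian by Step 1. In both squares the term at $q$ is contractible, since $a=0$ and $\HH(\mathbf P)=0$. So the map at $u=\id$ is the induced map on fibers
\[
\fib\big(\Map(e,\id_{\bD})\to\Map(fe,f)\big)\to\Map(\tr e,H(f)).
\]
Thus $\theta_\varphi$ is the composite in (R2). This proves the theorem. \qed

\section{Calabi-Yau objects and field theories}\label{sec-tft}

This section supplies the absolute statement that we shall apply to the interior. A reader who accepts \cite[Theorems 4.2.11 and 4.2.13]{Lur} may omit Subsections \ref{ss-frob} and \ref{ss-closed}.

\ssec{Recollections on bordism categories}

\sssec{}
The objects of the open-closed category $\OC$ are compact $1$-manifolds. A morphism $M\to N$ is a surface whose boundary consists of $M$, $N$ and a free part, such that each component meets $M$ or the free part. Mapping spaces are the moduli spaces of such surfaces \cite{BSZ}. Let $\cO\subset\OC$ be the full subcategory on disjoint unions of the interval $I$.

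Taking free boundaries gives a symmetric monoidal functor $\partial:\OC\to\Bord_1$. An embedding $M\subset N$ makes the cylinder $N\times[0,1]$ a morphism $M\to N$. Precomposition with this cylinder only relabels $N\setminus M$ as free. So these cylinders are cocartesian, and $\partial$ is a symmetric monoidal cocartesian fibration. Let
\[
\cS:\Bord_1\to\mathrm{Cat}
\]
be the corresponding lax symmetric monoidal functor. Its value $\Bord^+:=\cS(\emptyset)$ is the category of closed $1$-manifolds and of surfaces each of whose components has an input.

\sssec{}
Let $F:\Bord_1\to\mathrm{Cat}$ be lax symmetric monoidal. A compact $1$-manifold $M$, viewed as a morphism $\emptyset\to\partial M$, gives an object $[M]:=M_!(1)\in F(\partial M)$. Let $\epsilon:\partial I\to\emptyset$ be the cap, so that $\epsilon\circ I=S^1$. A \emph{non-degenerate trace} on $F$ is an $SO(2)$-invariant map $\theta:[S^1]\to1$ such that, for every $S\in\Bord_1$, the map $\id\otimes\theta$ is the counit of an adjunction
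\begin{equation}\label{adj}
\epsilon_!:F(S\sqcup\partial I)\rightleftarrows F(S):I_!.
\end{equation}

\begin{thm}[Lurie]\label{ncch}
The disk $S^1\to\emptyset$ is a non-degenerate trace on $\cS$. Evaluation on it identifies the space of symmetric monoidal transformations $\cS\to F$ with the space of non-degenerate traces on $F$.
\end{thm}

\sssec{}\label{inputs}
The proof uses the following results.
\begin{enumerate}
\item $\Bord_1$ is the free symmetric monoidal category on a dualizable object \cite{Hpz}.
\item Let $W$ be a compact connected surface with nonempty boundary and finitely many marked boundary intervals, and let $\Diff(W)$ fix these intervals pointwise. For the unmarked disk and the unmarked annulus, $\Diff(W)$ is equivalent to $SO(2)$ and $O(2)$ respectively. In all other cases its components are contractible, and for a marked disk it is contractible \cite{Gra}.
\item Suppose that $W$ is neither a disk nor the unmarked annulus. Consider ribbon graphs with all vertices of valence at least $3$, equipped with an isotopy class of identifications of the thickening with $W$, where legs correspond to marked intervals. With collapses of forests as morphisms, they form a weakly contractible category. This is the ribbon graph theorem \cite{Har,Cos2,Gia}.
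\item Let $\cV$ be a symmetric monoidal category with geometric realizations, preserved by the tensor product in each variable. Then the restriction $\Fun^\otimes(\OC,\cV)\to\Fun^\otimes(\cO,\cV)$ has a fully faithful left adjoint $\iota_!$. Its image consists of the functors $Z$ for which $\int_{S^1}Z(I)\to Z(S^1)$ is invertible. This is the main theorem of \cite{BSZ}.
\end{enumerate}

\ssec{Frobenius algebras}\label{ss-frob}

\sssec{}
By a cyclic operad $Q$ we mean a one-coloured cyclic operad in sets, with operations $Q((S))$ indexed by nonempty finite sets and with a unit in $Q((2))$. Let $\Env(Q)$ be the symmetric monoidal envelope of its underlying operad. Grafting makes $Q((-))$ a presheaf on the full subcategory of nonempty sets in $\Env(Q)$. Let $\Lambda_Q$ be the category of elements of this presheaf. For the use of this right module to encode the cyclic structure, compare \cite{Ste,Wil}.

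A \emph{Frobenius $Q$-algebra} in $\cV$ is an algebra $a:\Env(Q)\to\cV$ with a cocone from $a|_{\Lambda_Q}$ to $1$, such that the symmetric pairing $b:a\otimes a\to1$ attached to the unit of $Q$ is a duality. Such algebras are corepresented by a symmetric monoidal category $\cF(Q)$.

Let $\Ass((S))$ be the set of cyclic orders on $S$, so that $\Lambda_{\Ass}$ is Connes' cyclic category. By \ref{inputs}(2), $\Ass((-))$ is the subpresheaf of $\Map_{\cO}(-,\emptyset)$ formed by the disks. So $I$ is a Frobenius $\Ass$-algebra in $\cO$. The next statement is also from \cite[\S4.2]{Lur}, and a proof by Barkan and Steinebrunner is announced in \cite{BSZ}.

\begin{prop}\label{open}
The resulting functor $\cF(\Ass)\to\cO$ is an equivalence.
\end{prop}

\sssec{Proof of Proposition \ref{open}, Step 1: graphs}\label{graphs}
Let $G$ be a small symmetric monoidal category and $X$ a presheaf on $G$. Let $G[X]$ be obtained by freely adjoining a map $X\to1$. Comparing universal properties gives $\PSh(G[X])\simeq\Mod_{\Sym X}(\PSh(G))$, and so
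\[
\Map_{G[X]}(g,1)\simeq(\Sym X)(g).
\]
Suppose that $G$ is a one-dimensional bordism category and that $X$ is a colimit of representables indexed by a groupoid $\cX$. Then this space is the moduli space of graphs with legs $g$ and with vertices labelled by $\cX$. Edges and circles without vertices are allowed, and the automorphisms of such a circle are its diffeomorphisms.

The functor $R\mapsto\Mod_R$, from commutative algebras in $\PSh(G)$ to $\PSh(G)$-algebras, is fully faithful and preserves colimits \cite[\S4.8.5]{HA}. Sifted colimits of commutative algebras are computed pointwise. Hence, for a simplicial diagram under $G$ with terms of the form $G[X]$, the mapping spaces of the colimit are the realizations of the mapping spaces of the terms.

\sssec{Step 2: self-dual objects}
Let $\cU$ be freely generated by an object $a$ with a symmetric duality $b$. We check that the functor from $\cU$ to the unoriented bordism category $\Bord_1^{\rm un}$ is an equivalence.

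If a symmetric map $b:a\to a^\vee$ has a left inverse $\gamma$, then the transpose $\gamma^t$ is a right inverse. So the space of left inverses is contractible if $b$ is invertible, and empty otherwise. Thus $\cU$ is obtained from $\Bord_1$ by adjoining a symmetric $b$, a map $\gamma$, and a homotopy $\gamma b\simeq\id$. The bar construction for the last pushout presents $\cU$ as the realization of
\[
\cU_n=\Bord_1[b,\gamma,s_1,\dots,s_n],\qquad s_m:a\to a.
\]
Morphisms of $\cU_n$ are $1$-manifolds with labelled vertices, and the functor to $\Bord_1^{\rm un}$ erases the vertices.

Put $\cU_n'=\cU_n\times_{\Bord_1^{\rm un}}\Bord_1$. Its morphisms carry an additional global orientation, along which we read the labels. The two positively oriented points and the connected bordisms between them form the free category $J_n$ on the arrows $b,\gamma,\gamma^t,s_m,s_m^t$. By Step 1, $\cU_n'$ is the free symmetric monoidal category with duals on $J_n$. The colimit of the $J_n$ is freely generated by an arrow with a left and a right inverse, so it is a point. Hence $\colim\cU_n'\simeq\Bord_1$.

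By Step 1 again, the mapping spaces of $\cU$ have contractible fibers over all orientable bordisms. Every $1$-manifold is orientable, so $\cU\simeq\Bord_1^{\rm un}$. In particular, the functor $\cU\to\cO$ classifying $I$ is the functor that thickens a $1$-manifold to its cotangent disk bundle.

\sssec{Step 3: free cyclic operads}
Let $T$ be the free cyclic operad monad, and let $X$ be a collection of sets $X((S))$ with an equivariant map to $\Ass$. Then $Q=TX$ consists of $X$-labelled trees with at least one leg. These trees are planar, so they have no non-trivial automorphisms fixing the legs.

Let $\cX$ be the groupoid of pairs $(S,x)$ with $x\in X((S))$, and let $\cX_*$ be the groupoid of triples $(S,x,s)$ with $s\in S$. The underlying operad of $Q$ is free on a $\Sigma$-free collection. An algebra over it is an object $a$ with maps $m_{x,s}:a^{\otimes S\setminus s}\to a$ indexed by $\cX_*$.

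A tree is the homotopy pushout of its sets of edges and of vertices along its set of flags, and it is contractible. So $Q((-))$ is the pushout of the presheaves of trees with a marked edge, flag or vertex. Writing $y$ for the Yoneda embedding, these presheaves are
\begin{equation}\label{treepush}
y(2)_{h\Sigma_2}\longleftarrow\colim_{\cX_*}y(S)\longrightarrow\colim_{\cX}y(S).
\end{equation}
A cocone on $a|_{\Lambda_Q}$ therefore consists of a symmetric pairing $b$, maps $t_x:a^{\otimes S}\to1$ indexed by $\cX$, and homotopies $b(m_{x,s}\otimes\id)\simeq t_x$ indexed by $\cX_*$. When $b$ is a duality, the space of choices of $m_{x,s}$ together with its homotopy is contractible. By Step 2, we conclude that $\cF(TX)$ is obtained from $\Bord_1^{\rm un}$ by freely adjoining the $t_x$.

\sssec{Step 4: resolution}
Let $Q_n=T^{n+1}\Ass$ be the bar resolution, so that $|Q_\bullet((S))|\simeq\Ass((S))$. In each degree, the nerves of $\Env(Q_n)$ and $\Lambda_{Q_n}$ are coproducts of finite products of the sets $Q_n((S))$. Their colimits are therefore $\Env(\Ass)$ and $\Lambda_{\Ass}$. It follows that $\cF(\Ass)\simeq\colim\cF(Q_n)$.

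By Steps 1 and 3, $\Map_{\cF(\Ass)}(a^{\otimes S},1)$ is the realization of the spaces of graphs with legs $S$ and vertices labelled by $T^n\Ass$. The map to $\Map_{\cO}(S,\emptyset)$ thickens edges to strips and vertices to disks. The functor in Proposition \ref{open} is essentially surjective, and all objects are self-dual. So it suffices to show that this map is an equivalence. Both sides decompose into connected pieces, so we work over one connected surface $W$.

\sssec{Step 5: Conclusion}\label{step5}
If $W$ is a marked disk, the graphs are trees, and the claim is that $|Q_\bullet((S))|\simeq\Ass((S))$.

Let $W$ be the unmarked disk, and consider the natural map
\[
\colim_{(S,q)\in\Lambda_Q}\Map_{\Env(Q)}(\emptyset,S)\to\Map_{\cF(Q)}(1,1).
\]
For $Q=TX$, formula \eqref{treepush} presents the source as the pushout of the groupoids of legless trees with a marked edge, flag or vertex. Its fiber over a legless tree is that tree. So the map is an equivalence onto the components of trees. After realization, the part over $W$ is thus $|\Lambda_{\Ass}|$. The fiber of $|\Lambda_{\Ass}|\to B\Diff(W)$ is the classifying space of the category of nonempty configurations of intervals in $\partial W$. This is the paracyclic category, which is weakly contractible.

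Let $W$ be the unmarked annulus, and let $Q'\subset Q$ consist of the operations with two legs. We have $(TX)'=TX'$, where $X'$ consists of the trees with exactly one vertex on the path between the two legs. A connected legless $X$-labelled graph with one cycle is the same as a circle of $X'$-labelled vertices. So we may replace $Q_\bullet$ by $Q'_\bullet$, which resolves the trivial cyclic operad. By the argument of Step 4, the realization is the component $BO(2)$ of a circle in $\Bord_1^{\rm un}$. Thickening identifies this component with $B\Diff(W)$.

In the remaining cases, $\Diff(W)$ has contractible components, and the automorphism group of each graph injects into $\pi_0\Diff(W)$. Indeed, that group is trivial if the graph has a leg. If it has none, then $\chi(W)<0$, and no non-trivial periodic diffeomorphism is isotopic to the identity. So the fiber over $W$ is a simplicial set. It is the nerve of the category of ribbon graphs marked by $W$, in which a morphism $\Gamma\to\Gamma'$ exhibits $\Gamma$ as the result of substituting planar trees for the vertices of $\Gamma'$. A bare edge may be substituted for a bivalent vertex.

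Contracting all legless hanging trees is left adjoint to the inclusion of the graphs without univalent vertices. Among those graphs, erasing the bivalent vertices is right adjoint to the inclusion of the graphs with all valences at least $3$. So the fiber is contractible by \ref{inputs}(3). \qed

\ssec{The closed sector}\label{ss-closed}

\sssec{Proof of Theorem \ref{ncch}, Step 1}
Let $\pi:\int F\to\Bord_1$ be the Grothendieck construction. A transformation $\cS\to F$ is a symmetric monoidal lift $Z:\OC\to\int F$ of $\partial$ that preserves cocartesian morphisms. By cancellation and monoidality, it is enough that $Z$ preserve the two cocartesian morphisms $\emptyset\to I$ and $\emptyset\to S^1$.

We first consider lifts over $\cO$ that preserve $\emptyset\to I$. By Proposition \ref{open}, these are the lifts of the Frobenius algebra $\partial I$ whose unit is cocartesian. The underlying algebra is then the unit algebra $[I]$ of the monoidal category $F(\partial I)$.

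To lift the cocone, transport the diagram $\Lambda_{\Ass}\to\int F$ along it to the fiber $F(\emptyset)$. The result is
\[
\Lambda_{\Ass}\to B\Diff(S^1)\xrightarrow{[-]}F(\emptyset).
\]
By \ref{step5}, the first arrow is an equivalence on classifying spaces. So a lift of the cocone is an invariant map $\theta:[S^1]\to1$.

The resulting pairing is a duality if and only if it induces equivalences
\[
\Map(x,y\otimes[I])\to\Map(x\otimes[I],y)
\]
for all $x,y\in\int F$. The corresponding map in $\Bord_1$ is an equivalence. On the fibers over a bordism $\phi$, we find the map $\Map(\phi_!x,I_!y)\to\Map(\epsilon_!\phi_!x,y)$ induced by $\theta$. So the pairing is a duality exactly when $\theta$ is non-degenerate. Taking $F=\cS$, we see in particular that the disk is non-degenerate.

\sssec{Step 2: Conclusion}
It remains to show that each such lift $Z$ extends uniquely to $\OC$. Only the objects $[M]$ are involved, so we may enlarge the values of $F$. Extend $\PSh(F(-))$ by colimits to a lax symmetric monoidal functor from $\PSh(\Bord_1)$ to presentable categories, and let $\pi:\mathcal E\to\PSh(\Bord_1)$ be its Grothendieck construction. A colimit in $\mathcal E$ is computed by transporting the diagram to the fiber over the colimit in the base, and taking the colimit there. Thus $\mathcal E$ is cocomplete, and both $\pi$ and the tensor product preserve colimits. By \ref{inputs}(4), $\pi$ commutes with $\iota_!$.

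So $\iota_!Z$ lifts $\iota_!(\partial|_{\cO})$. Let $Z'$ be its cocartesian transport along the counit $\iota_!(\partial|_{\cO})\to\partial$. The functor $Z\mapsto Z'$ is left adjoint to the restriction of lifts, and its unit is invertible.

The diagram defining $\int_{S^1}[I]$ consists of cocartesian morphisms, and its indexing category has the initial object $\emptyset$. Hence $1\to\int_{S^1}[I]$ is cocartesian, and $Z'$ preserves cocartesian morphisms. Conversely, let $Z''$ be any extension of $Z$ that preserves them. For each $M$, the counit $Z'(M)\to Z''(M)$ is a map between two cocartesian transports of $1$ along the same bordism. It is therefore invertible. \qed

\ssec{Degree shifts}

\sssec{}\label{twist}
Let $P$ be the Picard groupoid of spectra. It maps to every stable symmetric monoidal category. The sphere $\mathbb S^d$, with the trivial circle action, is a non-degenerate trace on the constant functor $BP$. By Theorem \ref{ncch}, it defines a transformation $\lambda_d:\cS\to BP$. Let $\cS_d$ be the fiber of $\lambda_d$, and put $\Bord_d^+=\cS_d(\emptyset)$.

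A \emph{field theory of degree $d$} in a stable symmetric monoidal category $\cV$ is a symmetric monoidal functor $\Bord^+_d\to\cV$ under $P$. If $H$ is the image of $[S^1]$, a surface $W$ acts by a map $\lambda_d(W)\otimes H^{\otimes p}\to H^{\otimes q}$. For $\cV=\bA^{\op}$, we read surfaces backwards and obtain maps of the same form in $\bA$, for the surfaces each of whose components has an output.

The twist can be made explicit. Real singular chains give a symmetric monoidal functor from $\OC$ to cospans of perfect complexes. The classifying space of the latter deloops $K(\mathbb R)$, which maps to $P$ by $V\mapsto\mathbb S^{dV}$. The composite sends the disk to $\mathbb S^d$ with the trivial action. By the uniqueness in Theorem \ref{ncch}, $\lambda_d(W)$ is the sphere of $d$ times the virtual vector space $H_*(W,\partial_{\rm out}W;\mathbb R)$. Its dimension is $d\chi(W)$, and in ordinary homology it gives the determinant twist of \cite{Cos1}.

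\sssec{}
A dualizable object $Z\in\cB$ gives a lax symmetric monoidal functor $F_Z(S)=\cB(1,Z^{\otimes S})$, for which $[S^1]=\HH(Z)$.

\begin{cor}\label{absolute}
A Calabi-Yau structure $\theta$ of dimension $d$ on $Z$ determines a symmetric monoidal transformation $\cS_d\to F_Z$ under $P$ that carries the disk to $\theta$. It is natural in $(\cB,Z,\theta)$. In particular, $\HH(Z)$ carries a field theory of degree $d$.
\end{cor}

\begin{proof}
Let $F_Z/P$ be the pointwise quotient by the action of $P$. It is lax symmetric monoidal, and it maps to $BP$ with fiber $F_Z$. Its mapping space from $x$ to $y$ lies over $P$, with fiber $\Map(\ell\otimes x,y)$ over $\ell$. So $\theta:\mathbb S^d\otimes\HH(Z)\to1$ defines a trace on $F_Z/P$. This trace is non-degenerate, since fiberwise over $P$ the adjunction \eqref{adj} is induced by $\ev\dashv\coev[-d]$. Theorem \ref{ncch} gives a transformation $\cS\to F_Z/P$, and identifies its composite to $BP$ with $\lambda_d$. Now take fibers.
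\end{proof}

\sssec{}\label{genus0}
The surfaces of genus zero with one input form the framed little disks operad $fE_2$. So the circle is a framed $E_2$-coalgebra in $\Bord^+$, on which $SO(2)$ acts by rotation.

The space of framed $E_2$-coalgebras in $BP$ is contractible, because the envelope of $fE_2$ has an initial object. Hence framed $E_2$-coalgebras in $\Bord^+$ lift uniquely to $\Bord_d^+$. A field theory of degree $d$ on $H$ thus makes $H[d]$ a framed $E_2$-coalgebra. We call this its \emph{genus zero part}.

\section{The relative cyclic Deligne conjecture in all genera}\label{sec-main}

\ssec{The field theory of a relative Calabi-Yau structure}

\sssec{}
We treat the two cases of Theorem \ref{intro-main} together.
\begin{itemize}
\item In the proper case, let $\cB=\Lin$, and let $f:\bD\to\bC$ be the given functor.
\item In the smooth case, let $\cB=\Lin^{\co}$, and let $f:\bD\to\bC$ be the right adjoint of the given functor.
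\end{itemize}
In both cases $f$ has a relative Calabi-Yau structure $\theta$ in the sense of \ref{relcy}, and $\Omega\cB$ is $\bA$ or $\bA^{\op}$ respectively. The restriction of $\theta$ along $H(0\to\bC)\to H(f)$ is a relative Calabi-Yau structure on $0\to\bC$.

The \emph{Mukai pairing} of a proper object $Z$ is the map $\HH(Z)^{\otimes2}\simeq\HH(Z^\vee\otimes Z)\to1$ induced by $\ev_Z$. In the smooth case, the symmetries in \ref{traces} identify it with the map induced in $\bA$ by $\coev_Z$, which is the Chern character of the diagonal.

\begin{thm}\label{main}
The object $H(f)\in\Omega\cB$ carries a field theory of degree $d$ with the following properties.
\begin{enumerate}
\item In the smooth case, its genus zero part, viewed as an algebra in $\bA$, is equivalent to the framed $E_2$-algebra of \cite[\S4.1]{BR}. In the proper case, the dual of its genus zero part is equivalent to the framed $E_2$-algebra of \cite[\S4.3]{BR}.
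\item The cylinder with two inputs acts, up to sign, by the restriction of the Mukai pairing of $\bD$ along $H(f)\to\HH(\bD)$.
\item The map $H(0\to\bC)\to H(f)$ underlies a map of field theories.
\end{enumerate}
\end{thm}

\sssec{Construction}\label{construction}
In the proper case, put $\fB=\Lin$. In the smooth case, let $\cB_0\subset\Lin$ be the small sub-$2$-category whose objects are the tensor products of $0,\bC,\bD$ and their duals, and whose $1$-morphisms are the $\kappa$-compact ones. Then put $\fB=\widehat{\cB_0^{\co}}$.

In either case $f$ has an interior $\bY$ in the stable $2$-ring $\fB$. By Theorem \ref{interior}, $\theta$ is a Calabi-Yau structure on $\bY$. Corollary \ref{absolute} gives a field theory on $\HH(\bY)\simeq H(f)$. In the smooth case its values are shifts of tensor powers of $H(f)$. They lie in the full subcategory $\Omega\cB_0^{\co}\subset\Omega\fB$, which is also a full subcategory of $\bA^{\op}$. So in both cases we have a field theory in $\Omega\cB$.

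\sssec{Proof of (2)}
The Mukai pairing of $\bY$ is the composite
\[
\tr(\id_{\bY^\vee\otimes\bY})\to\tr(\ev^r\ev)\simeq\ev\,\ev^r\to1
\]
of a unit and a counit. The transformation $\cS_d\to F_{\bY}$ preserves the counit of the shifted adjunction \eqref{adj}, and hence also its unit. In $\cS$ the counit is the disk and the unit is the saddle. The composite is therefore a pair of pants with its output capped off, which is the cylinder. The sign is the choice of a trivialization of $\lambda_d$ on the cylinder.

The map $\HH(v)$ is additive in exact triangles of left adjoints $v:Z\to1$. Indeed, such a triangle is a left adjoint $Z\to\Fun(\Delta^1,\Spt)\otimes1$, and the universal case follows from \ref{traces}(3). By \eqref{evs}, the Mukai pairing of $\bY$ is therefore the alternating sum of the restrictions of the Mukai pairings of $\bD$, $\bC$ and $\mathbf P$. The last two restrictions vanish, because $\HH(h)$ and $\HH(q)$ factor through $\HH(\mathbf P)=0$. \qed

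\sssec{Proof of (3)}
The map in question is $\HH(k)$, for $k:\bY^\circ\to\bY$. Regard $k$ as a dualizable object of $\fB^{\to}$. Its evaluation has components $\ev_{\bY^\circ}$ and $\ev_{\bY}$, and its $2$-cell is induced by the invertible unit $\id\to k^rk$. An oplax square with an invertible $2$-cell, whose components are left adjoints, is a left adjoint \cite[\S4]{Hau}. So $k$ is proper.

The pair $(\theta^\circ,\theta)$ is a Calabi-Yau structure on $k$, since invertibility of $2$-morphisms is detected on components. Corollary \ref{absolute} gives a field theory in $\Omega\fB^{\to}=\Fun(\Delta^1,\Omega\fB)$. By naturality, its source and target are the theories of $\bY^\circ$ and $\bY$. \qed

\ssec{Comparison in genus zero}

To prove (1), we carry out the construction of \cite{BR} in a universal example, where it is determined by a self-map of the operad $fE_2$.

\sssec{}\label{BRrecall}
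Let $\cV$ be presentably symmetric monoidal. Consider triples $(R,M,m)$, where $R$ is an $E_2$-algebra in $\cV$, $M$ is a circle-equivariant module over $\int_{S^1}R$, and $m$ is an invariant vector of $M$. The recognition theorem of \cite[\S3.3]{BR} identifies framed $E_2$-algebras with the full subcategory of triples for which action on $m$ is an isomorphism $R\to M$. The underlying object with circle action is $M$, and the unit is $m$.

The triples used in \cite{BR} make sense in any $2$-ring $\fB$, with $\cV=\Omega\fB$. Let $Z$ be a smooth or proper Calabi-Yau object, or a morphism with a relative Calabi-Yau structure, and let $H$ be its absolute or relative Hochschild homology. Let $R=\HHc(Z)$ be the endomorphism algebra of the unit of the $\cV$-linear monoidal category $\End(Z)$. It is the universal $E_2$-algebra for which $\Mod_R$ acts on $Z$. Applying $\HH$ to this action makes $H$ a module over $\HH(\Mod_R)\simeq\int_{S^1}R$, where the last identification is taken compatibly with base change. Put
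\[
M=H[-d]\ \text{ in the smooth case},\qquad M=(H[d])^\vee\ \text{ in the proper case},
\]
and $m=\theta$. The map $R\to M$ is invertible by the arguments of \cite[\S\S4.1, 4.3]{BR}. These use only adjunctions and, in the relative case, exact triangles. We write $\BR(Z)$ for the resulting framed $E_2$-algebra. In the absolute case $\fB$ need not be stable, provided that shifts are defined by a given map $P\to\cV$.

A map of $2$-rings $\Phi$ carries the action of $R$ on $Z$ to an action of $\Phi R$ on $\Phi Z$. This gives a map of triples, and so a map of framed $E_2$-algebras
\begin{equation}\label{BRnat}
\Phi\BR(Z)\to\BR(\Phi Z).
\end{equation}
On underlying objects it is the evident comparison map for $M$. In particular, it is invertible in the smooth case. In the proper case $\Phi$ need not preserve the dual of $H$, and we use the following substitute.

\begin{lem}\label{predual}
Let $Z$ be a proper Calabi-Yau object of a $2$-ring. Then $\BR(Z)$ is the dual of a framed $E_2$-coalgebra structure on $H[d]$, with counit $\theta$ and the given circle action. This coalgebra is preserved by maps of $2$-rings.
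\end{lem}

\begin{proof}
Let $\cW$ be the category of $\cV$-enriched functors from the $\kappa$-compact objects $\cV^\kappa$ to $\cV$, with Day convolution \cite{Hin}. It is a commutative $\cV$-algebra, functorial in $\cV$, whose unit is the inclusion. For $v\in\cV^\kappa$, the dual $Dv$ of $v\otimes1_{\cW}$ in $\cW$ is the corepresentable functor $\underline{\mathrm{Hom}}(v,-)$. Hence the lax symmetric monoidal functor
\[
D:(\cV^\kappa)^{\op}\to\cW
\]
is fully faithful, strongly monoidal, and compatible with change of $\cV$. The right adjoint $\Gamma:\cW\to\cV$ of the structure map is evaluation at $1$. It preserves the unit, so $\Gamma D$ is the usual lax monoidal duality of $\cV$.

Now extend scalars to the $2$-ring $\Mod_{\cW}(\fB)$, whose unit has endomorphism category $\cW$. There $\BR(Z\otimes_{\cV}\cW)$ is an algebra structure on $D(H[d])$. It therefore comes from a unique coalgebra structure on $H[d]$. Since $D$ is compatible with change of $\cV$, the maps \eqref{BRnat} between these extensions are invertible. This proves naturality. Finally, \eqref{BRnat} for the extension of scalars itself is adjoint to a map of algebras $\BR(Z)\to\Gamma D(H[d])$, which is the identity on underlying objects.
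\end{proof}

\begin{lem}\label{rigid}
A self-map of the operad $fE_2$ that induces the identity on $\pi_1SO(2)$ is homotopic to the identity.
\end{lem}

\begin{proof}
The operad $E_2$ is the fiber of the map from $fE_2$ to the cocartesian operad $BSO(2)^{\sqcup}$, and $fE_2\simeq(E_2)_{hSO(2)}$; see \cite[\S2.1]{HKK}. Since $E_2$ is unital with a contractible space of colours, $\Map(E_2,BSO(2)^{\sqcup})\simeq BSO(2)$. Hence
\[
\Map(E_2,fE_2)\simeq\Map(E_2,E_2)_{hSO(2)},
\]
where $SO(2)$ acts by postcomposition. By Horel's theorem \cite[Theorem 8.5]{Hor}, the map $O(2)\to\Map(E_2,E_2)$ is an equivalence. So the displayed space is equivalent to two points, and the same holds for its homotopy fixed points $\Map(fE_2,fE_2)$. The two points are the identity and the reflection, and the reflection inverts $SO(2)$.
\end{proof}

\begin{prop}\label{compare}
Let $Z$ be a Calabi-Yau object of a stable $2$-ring $\fB$. In the proper case, the genus zero part of its field theory is the coalgebra of Lemma \ref{predual}. In the smooth case, it is the algebra $\BR(Z)$.
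\end{prop}

\begin{proof}
Consider first the proper case. With Day convolution, $\Fun(\Bord_1,\Prk)$ is the free $2$-ring on a dualizable object. So $Z$ defines a map from it to $\fB$, whose right adjoint sends $1$ to the commutative algebra $F_Z$. Corollary \ref{absolute} gives a map of commutative algebras $\PSh(\cS_d)\to F_Z$, and hence a map of $2$-rings
\[
\Phi:\fU:=\Mod_{\PSh(\cS_d)}\big(\Fun(\Bord_1,\Prk)\big)\to\fB.
\]
The tautological object $Z_0\in\fU$ has $F_{Z_0}=\PSh(\cS_d)$. The adjunctions \eqref{adj} for $\cS$ give shifted adjunctions for $\cS_d$, and these extend to presheaves. So the disk is a Calabi-Yau structure on $Z_0$, and $\Phi$ carries it to that of $Z$. Moreover $\Omega\fU=\PSh(\Bord_d^+)$, and on representables $\Omega\Phi$ is the field theory of $Z$.

By Lemma \ref{predual}, it suffices to treat $Z_0$. Its coalgebra is representable, so it is a coalgebra in $\Bord_d^+$. By \ref{genus0}, it is determined by its image in $\Bord^+$. That image is a map from $fE_2$ to the operad of connected surfaces with one input. The map sends the nullary operation to the disk, and $SO(2)$ to the rotations. Capping all the outputs of any surface in its image therefore gives the disk, so the surface has genus zero. We thus have a self-map of $fE_2$, which is homotopic to the identity by Lemma \ref{rigid}.

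In the smooth case, Corollary \ref{absolute} for $\fB^{\co}$ gives a transformation $\cS_d^{\op}\to F_Z$. The same argument applies with $\cS_d^{\op}$ in place of $\cS_d$, and with the isomorphism \eqref{BRnat} in place of Lemma \ref{predual}.
\end{proof}

\sssec{Proof of Theorem \ref{main}(1)}
In the proper case, $R=\HHc(f)$ acts on the diagram $\bD\to\bC\leftarrow\bK\otimes\bC$, and hence on the pullback square \eqref{square}. This gives a map of $E_2$-algebras $R\to\HHc(\bY)$. It also makes $\HH(\bY)\simeq H(f)$ an isomorphism of circle-equivariant $\int_{S^1}R$-modules. We obtain a map of triples that is invertible on $M$, and so $\BR(f)\simeq\BR(\bY)$. Now apply Proposition \ref{compare}.

In the smooth case, write $g:\bC\to\bD$ for the given functor, a morphism of $\cB_0$. Let $\cB_1\subset\fB^{\co}$ be the small sub-$2$-category on the tensor products of the objects of $\cB_0$, of $\bK$ and $\bY$, and of their duals, with the $\kappa$-compact $1$-morphisms. We have maps of $2$-rings
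\[
\Lin\longleftarrow\widehat{\cB}_0\longrightarrow\widehat{\cB}_1.
\]
Both are fully faithful on $\Omega\cB_0$, and both preserve $\BR(g)$ by \eqref{BRnat}. So we may compute $\BR(g)$ in $\widehat{\cB}_1$, where $\bY$ is a smooth Calabi-Yau object.

The right adjoints of \eqref{square} form an excision square in the opposite of $\widehat{\cB}_1^{\co}$. By Lemma \ref{cartesian}, they exhibit $\bY$ as the pushout of $\bD\xleftarrow{g}\bC\to\bK\otimes\bC$ in $\widehat{\cB}_1$. Thus $\HHc(g)$ acts on this square, and as before we obtain $\BR(g)\simeq\BR(\bY)$. By Proposition \ref{compare} and the naturality in Corollary \ref{absolute}, this is the genus zero part of the theory constructed in \ref{construction}. \qed

\sssec{}
The fiber sequence of \cite{BR} also extends to all genera. Let $\mathrm{Surf}_d$ be the operad in spectra whose $n$-th term is the Thom spectrum of $\lambda_d$ over the moduli space of connected surfaces, of any genus, with $n$ inputs and one output.

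\begin{cor}\label{fiberseq}
In the smooth case,
\[
\HH(\bD)\to\HH(\bC\to\bD)\to\HH(\bC)[1]
\]
is a fiber sequence of $\mathrm{Surf}_d$-algebras, in which the fiber carries the operations with $n\geq1$.
\end{cor}

\begin{proof}
The second map is a map of algebras by Theorem \ref{main}(3). Once the nullary operations are discarded, the category of algebras is pointed, and its limits are computed in $\bA$.
\end{proof}

We do not construct operations with several outputs on the fiber. Note also that \cite{BR} obtains framed $E_2$-algebras from the weaker datum of a non-commutative orientation. Our extension requires smoothness or properness, which is what defines the operation in Theorem \ref{main}(2).

\ssec{Examples}

The relative Calabi-Yau structures below are those of \cite[\S5]{BD} and \cite[\S4.2]{BR}.

\sssec{String topology}
Let $M$ be a compact $E$-oriented $d$-manifold. The functor $\mathrm{Loc}(\partial M)\to\mathrm{Loc}(M)$ between local systems of $E$-modules has a relative left Calabi-Yau structure of dimension $d$, and its relative Hochschild homology is $\mathbf H_*(LM,L\partial M;E)$. Theorem \ref{main} therefore gives Theorem \ref{intro-string}. By Corollary \ref{fiberseq},
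\[
\mathbf H_*(LM;E)\to\mathbf H_*(LM,L\partial M;E)\to\mathbf H_*(L\partial M;E)[1]
\]
is a fiber sequence of $\mathrm{Surf}_d$-algebras, with non-unital fiber.

\sssec{Anticanonical divisors}\label{cubic}
Let $X$ be an integral Gorenstein variety of dimension $d$ over a perfect field, and let $Z$ be the zero scheme of a non-zero anticanonical section. We obtain a field theory of degree $d$ on $\HH(\mathrm{IndCoh}(Z)\to\mathrm{IndCoh}(X))$.

For instance, let $X$ be a smooth complex cubic threefold and $Z$ a smooth anticanonical divisor. Then $Z$ is a K3 surface, so its odd Hochschild homology vanishes. Hence the five-dimensional spaces $HH_{\pm1}(X)$ inject into relative Hochschild homology. The Chern character of the diagonal of $X$ is a non-degenerate copairing, because $X$ is smooth and proper. By Theorem \ref{main}(2), the cylinder with two outputs acts by a tensor whose component of bidegree $(1,-1)$ has rank $5$. In particular, the operations beyond the framed $E_2$-structure are non-zero.

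\end{document}
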